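\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\check H}
\newcommand{\Neck}{\mathcal{N}}
\DeclareMathOperator{\Lk}{Lk}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{co}{Corollary}
\theoremstyle{definition}
\newtheorem*{rk}{Remark}

\begin{document}

\title{CAT(0) Boundaries of a Group Need Not Be CE Equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina asked whether any two boundaries of a CAT(0) group are cell-like
equivalent. Guilbault and Mooney proved that they are, equivariantly, for
Croke-Kleiner admissible groups, and conjectured the same for all CAT(0) groups.

We answer Bestvina's question in the negative. For each $d\ge3$ we construct a
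torsion-free group acting geometrically on two $d$-dimensional CAT(0) complexes
whose boundaries are not cell-like equivalent. The equivariant version fails
already in dimension two, where a single group can have continuum many pairwise
inequivalent boundaries. All of the examples contain a flat plane in which an
arbitrarily small change of metric twists a geodesic ray into a logarithmic spiral.
\end{abstract}

\maketitle

This paper settles the following problem, which is Question~2.6 of
\cite{BestvinaQuestions}.\medskip

\noindent\textbf{Bestvina's Cell-like Equivalence Question.}
\emph{Must two boundaries of the same CAT(0) group be cell-like equivalent?}\medskip

\noindent Two such boundaries need not be homeomorphic \cite{CK}, but they always
have the same shape \cite{Bestvina1996,Ontaneda}. The question proposes an
intermediate kind of uniqueness. Its equivariant version asks in addition that
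the equivalence respect the group actions. Guilbault and Mooney \cite{GM2} answered
the equivariant version positively for Croke-Kleiner admissible groups, and
conjectured that their method applies to every CAT(0) group. We show that
their theorem cannot be extended that far, even if equivariance is abandoned.

\begin{ThmA}
For every $d\ge3$ there is a torsion-free group which acts geometrically on two
$d$-dimensional CAT(0) complexes whose boundaries are not cell-like equivalent.
\end{ThmA}

Combining examples of different dimensions gives:

\begin{co}
For every $k$, some torsion-free CAT(0) group has $2^k$ boundaries, no two of
which are cell-like equivalent.
\end{co}

The equivariant version fails earlier, and more severely.

\begin{ThmB}
There is a group with continuum many geometric actions on $2$-dimensional CAT(0)
complexes, no two of which have equivariantly cell-like equivalent boundaries.
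\end{ThmB}

\begin{rk}
The dimension in Theorem~B is the least possible: a group acting geometrically on
a tree is hyperbolic, so all of its boundaries are equivariantly homeomorphic.
The group in Theorem~B has torsion, which the proof uses. We do not decide whether
Theorem~A holds for $d=2$, or whether one group can have infinitely many
boundaries up to non-equivariant cell-like equivalence.
\end{rk}

\section{Introduction}

A \emph{compactum} is a compact metric space. It is \emph{cell-like} if it has
the shape of a point, and a map of compacta is \emph{cell-like} if all of its
fibers are. Compacta $A$ and $A'$ are \emph{cell-like (CE) equivalent} if they are
joined by a finite chain of compacta and cell-like maps
\[
A\longleftarrow Z_1\longrightarrow Z_2\longleftarrow\cdots\longrightarrow A'.
\]
The equivalence is \emph{equivariant} if a given group acts on every term and
every map commutes with the actions. We put no restriction on the dimensions of
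the intermediate spaces.

We write $\cH^*$ for \v Cech cohomology and $H_c^*$ for its compactly supported
version, with integer coefficients. A map of compacta is \emph{acyclic} if each
fiber has the \v Cech cohomology of a point. Cell-like maps are acyclic, and this
is the only property of them that we use. We need the following standard facts
(see \cite{Spanier}, especially Chapter~6).
\begin{itemize}
\item[(H1)] An acyclic map induces isomorphisms on $\cH^*$ (Vietoris--Begle).
\item[(H2)] For a compactum $A$, the group $\cH^1(A)$ is the group of homotopy
classes of maps $A\to S^1$. Two such maps are homotopic exactly when their
quotient is $e^{i\psi}$ for a continuous $\psi:A\to\R$.
\item[(H3)] A closed subset $K$ of a locally compact space $E$ gives an exact
sequence
\[
\cdots\to H^n_c(E\setminus K)\to H^n_c(E)\to H^n_c(K)
\xrightarrow{\ \delta\ }H^{n+1}_c(E\setminus K)\to\cdots,
\]
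natural for proper maps. If $E$ is a contractible compactum, then $\delta$ is an
isomorphism for $n\ge1$.
\item[(H4)] If $K$ is closed in an oriented $d$-manifold $V$, then
$H^n_c(K)\cong H_{d-n}(V,V\setminus K)$. In particular $H^d_c(K)=0$ if $V$ is
connected and $K\ne V$.
\end{itemize}

\subsection{CAT(0) groups and their boundaries}
An action is \emph{geometric} if it is proper, cocompact and isometric. If $G$
acts geometrically on a proper CAT(0) space $X$, the visual boundary $\partial X$,
with the cone topology, is called a \emph{boundary} of $G$. The compactification
$\overline X=X\cup\partial X$ is contractible. If $H\subset X$ is closed and
convex, its closure in $\overline X$ is $\overline H=H\cup\partial H$.

Our spaces are universal covers of finite piecewise Euclidean complexes. From
\cite[II.4.14, II.5.2--5.6]{BH} we use the following.
\begin{itemize}
\item[(C1)] Such a complex is nonpositively curved exactly when its links are
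CAT(1). A finite piecewise spherical complex which is locally CAT(1) is CAT(1)
exactly when it contains no isometrically embedded circle of length less than
$2\pi$. For a graph, this says that the girth is at least $2\pi$.
\item[(C2)] A local isometry from a complete connected length space to a
nonpositively curved complex lifts to an isometric embedding of universal covers.
\end{itemize}
An embedded circle of length $2\pi$ in a graph of girth at least $2\pi$ is
isometrically embedded. Since small balls are cones over links, this gives:
\begin{itemize}
\item[(C3)] A map from a flat surface to a nonpositively curved $2$-complex which
is isometric on the cells of some subdivision, and injective on links, is a local
isometry.
\end{itemize}

\subsection{Positive results and the Guilbault--Mooney conjecture}
Bestvina's question has a positive answer for direct products of two infinite
groups, by a theorem of Mooney \cite{Mooney}. Guilbault and Mooney
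\cite{GM1,GM2} proposed a general approach. Let $G$ act geometrically on $X_1$ and
$X_2$, with basepoints $x_1$ and $x_2$. The \emph{F-set} consists of the pairs
$(\zeta_1,\zeta_2)\in\partial X_1\times\partial X_2$ for which some sequence
$g_n\in G$ satisfies $g_nx_1\to\zeta_1$ and $g_nx_2\to\zeta_2$. Its two
coordinate projections are the \emph{F-maps}. The Main Conjecture of \cite{GM2}
asserts that the F-maps are always cell-like, and the main theorem there shows
that their fibers are contractible when $G$ is Croke-Kleiner admissible. A
version of the conjecture for products of free and free abelian groups is proved
in \cite{GM1}.

\subsection{The main results}
Our examples come in families indexed by a small real parameter $t$, with
$|t|<\epsilon$. Within a family the underlying complex and the group action are
fixed, and only the metric varies. The basic family already contradicts the
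conjecture.

\begin{Thm}[An F-Fiber Which Is Not Cell-Like]\label{Thm:fiber}
There is a finite $2$-complex $Y$ with nonpositively curved piecewise Euclidean
metrics $Y_t$ having the following property. For the actions of $\pi_1Y$ on
$\widetilde Y_0$ and $\widetilde Y_t$, $t\ne0$, some fiber of the F-map to
$\partial\widetilde Y_0$ retracts onto a circle.
\end{Thm}

This rules out one particular equivalence. The next theorem rules out all of
them. It implies Theorem~A, since the fundamental group of a finite aspherical
complex is torsion-free.

\begin{Thm}[Main Theorem]\label{Thm:main}
For every $d\ge3$ there is a finite $d$-complex $N$ with nonpositively curved
piecewise Euclidean metrics $N_t$, depending continuously on $t$, whose universal
covers $X_t$ have the following property. For $t\neq0$, no chain of compacta and
acyclic maps joins $\partial X_t$ to $\partial X_0$.
\end{Thm}

Theorem~B follows from our last result.

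\begin{Thm}[The Boundary Remembers the Parameter]\label{Thm:equiv}
There is a virtually torsion-free group $\widehat G$ acting geometrically on
CAT(0) $2$-complexes $\widehat X_t$, $0\le t<\epsilon$, such that
$\partial\widehat X_t$ and $\partial\widehat X_{t'}$ are $\widehat G$-equivariantly
cell-like equivalent only if $t=t'$.
\end{Thm}

\subsection{Relationship to earlier constructions}
Ferry \cite{Ferry} showed that a ray spiraling onto a circle has the shape of a
circle without being CE equivalent to one, and Daverman and Venema \cite{DV} gave
higher-dimensional versions. Our obstruction is a cohomological form of this
phenomenon; the work lies in making it occur in the boundary of a group.
Staley \cite{Staley} showed that equivariant quasi-isometries can send geodesic
rays to paths with exotic limit sets. For his groups, however, the conjecture
holds \cite{GM1}. Our use of one torus for each type of triangle in a
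triangulation is suggested by the Dicks--Leary presentation of Bestvina--Brady
groups \cite{DL}. Other non-periodic flats in nonpositively curved $2$-complexes
were constructed by Wise \cite{Wise} and Kandybo \cite{Kandybo}. The cubical
manifold of Section~\ref{sec:main} and the doubling along mirrors in
Section~\ref{sec:equiv} are standard reflection constructions \cite{Davis}.

\section{An Obstruction to Cell-Like Equivalence}

For a compactum $A$, a map $u:A\to S^1$ and a number $c\ge0$, put
\[
A(u,c)=\{(x,s)\in A\times[-c,c] : u(x)=e^{is}\}.
\]
These compacta exhaust the infinite cyclic cover of $A$ determined by $u$. Call a
nonzero class $\alpha\in\cH^n(A)$ a \emph{spiral class} if there is a map $u$ such
that, for every $c$, the pullback of $\alpha$ under the projection $A(u,c)\to A$
is zero.

\begin{prop}\label{prop:invariant}
Let $f:Z\to A$ be an acyclic map of compacta. Then $A$ has a spiral class of
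degree $n$ if and only if $Z$ does.
\end{prop}

\begin{proof}
For any $u:A\to S^1$, the map $Z(uf,c)\to A(u,c)$ induced by $f$ is acyclic, since
its fibers are fibers of $f$. By (H1), $f^*$ is an isomorphism, and $\alpha$
vanishes on $A(u,c)$ exactly when $f^*\alpha$ vanishes on $Z(uf,c)$.

By (H1) and (H2), every map $v:Z\to S^1$ has the form $(uf)e^{i\psi}$ for some $u$
and some continuous real function $\psi$. Let $c'=\max|\psi|$. Adding or
subtracting $\psi$ in the second coordinate gives maps
$Z(uf,c)\to Z(v,c+c')$ and $Z(v,c)\to Z(uf,c+c')$ which commute with the
projections to $Z$. So a class vanishes on every $Z(v,c)$ exactly when it vanishes
on every $Z(uf,c)$.
\end{proof}

For the equivariant problem we will also need to shorten chains.

\begin{lemma}\label{lemma:span}
If $A$ and $A'$ are equivariantly CE equivalent, then there are a compactum $Z$
with a group action and equivariant acyclic maps $A\leftarrow Z\to A'$.
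\end{lemma}

\begin{proof}
Replace a segment $Z_1\to Z_2\leftarrow Z_3$ of the chain by the fiber product,
whose projections to $Z_1$ and $Z_3$ are acyclic. A composition of acyclic maps is
acyclic, by (H1) applied over each fiber of the second map. Now use induction on
the length of the chain.
\end{proof}

\section{A Spiraling Flat}\label{sec:flat}

\subsection{Triangulations of the Plane}
For $j\in\Z/6$ and an integer $k\ge0$ with $j\equiv k\pmod 2$, set
\[
z_{j,k}=3^k e^{i(j\pi/3+kt)}\in\C .
\]
Let $\Delta^\pm_{j,k}$ be the triangle with \emph{inner}, \emph{middle} and
\emph{outer} vertices $z_{j,k}$, $z_{j\pm1,k+1}$ and $z_{j,k+2}$. It is the image
of $\Delta^\pm_{0,0}$ under multiplication by $z_{j,k}$. Let $P$ be the nonconvex
hexagon with vertices $z_{j,0}$ ($j$ even) and $z_{j,1}$ ($j$ odd), divided into
six triangles by coning from $0$.

When $t=0$ all these triangles form a triangulation of $\C$: each of the six
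sectors between the rays $\arg z=j\pi/3$ is cut up by a zigzag. The squared side
lengths of $\Delta^\pm_{0,0}$ are then $7$, $63$ and $64$, so these two triangles
are acute.

Choose $\epsilon\in(0,1)$ so small that, for $|t|<\epsilon$, the triangles
$\Delta^\pm_{0,0}$ remain acute and we still have a triangulation of $\C$, with
the same combinatorics. To see that this is possible, consider the piecewise
affine map which fixes $0$ and moves each $z_{j,k}$ from its position at parameter
$0$ to its position at parameter $t$. Up to similarity there are only finitely
many vertex stars, so for small $t$ this map is a local homeomorphism. It is
proper, hence a homeomorphism of $\C$. We use it to identify the triangulations
for different $t$.

Let $\gamma$ be the broken line through $z_{0,0},z_{0,2},z_{0,4},\dots$. For
$t=0$ it is a straight ray. In general,
\begin{equation}\label{eq:arg}
\text{a continuous branch of $\arg$ along $\gamma$ takes the value $kt$ at $z_{0,k}$.}
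\end{equation}

Six triangles meet at $z_{j,k}$ when $k\ge2$. List their angles
$\theta_1,\dots,\theta_6$ counterclockwise, starting from the edge leading to
$z_{j,k+2}$. These acute angles are independent of $j$ and $k$, and their sum is
$2\pi$. The edge leading to $z_{j,k-2}$ lies between $\theta_3$ and $\theta_4$, so
$\theta_1+\theta_2+\theta_3=\pi$ when $t=0$. At $z_{j,1}$ the corner of $P$ takes
the place of $\theta_3,\theta_4$, and at $z_{j,0}$ it takes the place of
$\theta_2,\dots,\theta_5$.

\subsection{The Complex $Y_t$}
For each sign and each pair $(j,k)\in\Z/6\times\Z/8$ with $j\equiv k\pmod2$, take
a copy $T^\pm_{j,k}$ of the torus $(\R/18\Z)^2$. Give it the flat metric in which
$(3,1)$, $(3,0)$, $(0,0)$ are the inner, middle and outer vertices of a triangle
congruent to $\Delta^\pm_{0,0}$. Each torus contains three simple closed
geodesics
\[
a(s)=(s,0),\qquad b(s)=(9,s),\qquad r(s)=(3s,s)\qquad(s\in\R/18\Z).
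\]
Glue the tori together by the rules
\begin{equation}\label{eq:glue}
r(s)\in T^+_{j,k}\ \sim\ r(s)\in T^-_{j,k},\qquad\qquad
b(s)\in T^\pm_{j,k}\ \sim\ a(s)\in T^\mp_{j\pm1,k-1}.
\end{equation}
These identifications preserve length. Indeed, $r$ has speed $|z_{0,2}-1|$ in both
tori, while the curves in the second rule have speeds $|z_{\pm1,1}-1|$ and
$\frac13|z_{0,2}-z_{\mp1,1}|$, which are equal.

Define a map $\phi$ on $\Delta^\pm_{j,k}$ as follows. First apply the affine
isometry taking the inner, middle and outer vertices to
\[
(3^{k+1},3^k),\qquad(3^{k+1},0),\qquad(0,0),
\]
and then project to $T^\pm_{j,k}$, reading the index $k$ modulo $8$. Parameterize
each side from its endpoint farther from $0$. The outer--inner side is sent to
$r|_{[0,3^k]}$ and the outer--middle side to $a|_{[0,3^{k+1}]}$. If $k\ge1$, then
$3^{k+1}\equiv9\pmod{18}$, and the middle--inner side is sent to $b|_{[0,3^k]}$.
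By \eqref{eq:glue}, the definitions of $\phi$ on adjacent triangles agree.

If $k=0$, the middle--inner side is a side of $P$. It is sent to the segment
$\{3\}\times[0,1]$ in $T^\pm_{j,0}$, whose interior misses $a$, $b$ and $r$. Attach
$P$ to the union of the tori by $\phi|_{\partial P}$, and call the result $Y_t$.
We extend $\phi$ by the identity on $P$ to obtain a map $\phi:\C\to Y_t$. The
underlying space $Y$ and the map $\phi$ do not depend on $t$.

\begin{prop}\label{prop:flat}
The complex $Y_t$ is nonpositively curved, and $\phi:\C\to Y_t$ is a local
isometry.
\end{prop}

\subsection{Notes on Links}
The \emph{necklace} $\Neck$ is the metric graph made of six circles $S_m$
($m\in\Z/6$) of length $2\pi$, in which $S_m$ and $S_{m+1}$ share a pair of points
$x_m^\pm$ antipodal in both, and $x_{m-1}^+$ and $x_m^+$ are at distance
$\theta_m$ in $S_m$. Its \emph{rim} is the cycle of length $2\pi$ through the
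points $x_m^+$. A \emph{string} is a union of consecutive circles. An
\emph{excursion} from a subgraph is an embedded arc which meets that subgraph
exactly in its two endpoints.

\begin{lemma}\label{lemma:necklace}
\begin{enumerate}
\item The girth of $\Neck$ is $2\pi$.
\item An excursion from a string of one or two circles has length at least $\pi$.
An excursion from a string of three circles has length at least $\pi/2$.
\item If $t=0$, the four points $x_0^\pm,x_3^\pm$ are pairwise at distance at
least $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The circle $S_m$ has four edges, of lengths $\theta_m$ and $\pi-\theta_m$. Each
has length at least $\theta_m$, and two adjacent ones have total length $\pi$. Say
that an embedded edge path \emph{turns in $S_m$} if two consecutive edges of it
lie in $S_m$.

An embedded cycle using an edge of every circle has length at least
$\sum\theta_m=2\pi$. Any other embedded cycle lies in a string of at most five
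circles, and it turns in both the first and the last circle that it uses. If these
are different, its length is at least $2\pi$. If they are the same, the cycle is
that circle. This proves (1).

A path which turns has length at least $\pi$. A path which does not turn moves
monotonically around the necklace. In (2) such a path crosses all circles outside
the string, so its length exceeds $2\pi-q\pi/2$ for a string of $q$ circles. In
(3) it crosses $S_1,S_2,S_3$ or $S_4,S_5,S_6$, so its length is at least $\pi$.
\end{proof}

\begin{lemma}\label{lemma:links}
Every link of $Y_t$ is isometric to a subgraph of $\Neck$, in such a way that the
circles contributed by the tori form a string.
\end{lemma}

\begin{proof}
In each torus the three curves cross only at the points
\[
a(0)=r(0),\qquad a(9)=b(0),\qquad b(s)=r(s)\quad(s=3,9,15).
\]
Following the rules \eqref{eq:glue} from these points, we find that each
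equivalence class has one of four forms.
\begin{itemize}
\item[(A)] The six points $(9,9)\in T^\pm_{j,k}$, $(9,0)\in T^\pm_{j\mp1,k-1}$ and
$(0,0)\in T^\pm_{j,k-2}$. We call this class $y_{j,k}$.
\item[(B)] The four points $(9,s)\in T^\pm_{j,k}$ and
$(s,0)\in T^\mp_{j\pm1,k-1}$, where $s=3$ or $s=15$.
\item[(C)] Two points, each lying on exactly one of the curves.
\item[(D)] One point, lying on none of the curves.
\end{itemize}
Each point of a class contributes a circle of length $2\pi$ to the link. Two such
circles share an antipodal pair when their points are paired by a rule in
\eqref{eq:glue}. For $k\ge2$ we have $\phi(z_{j,k})=y_{j,k}$, and the six triangles
at $z_{j,k}$ map to corners at the six points in (A), one at each. So the link of
$y_{j,k}$ is $\Neck$, and $\phi$ takes the link of $z_{j,k}$ to the rim. The acute
angle at a crossing depends only on the sign of the torus and the two curves involved. Hence
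in case (B) the circles form the string $S_5\cup S_6\cup S_1\cup S_2$. In cases
(C) and (D) they form a string of two circles or of one.

It remains to add $P$. The list shows that $\phi$ embeds $\partial P$. An interior
point of a side has type (D), and $P$ adds an arc of length $\pi$ between antipodal
points of its circle. The resulting graph embeds in a string of two circles. The
point $\phi(z_{j,1})$ has type (B), and $P$ adds the arc of the rim which crosses
$S_3$ and $S_4$. The point $\phi(z_{j,0})$ has type (C), with circles $S_6$ and
$S_1$, and $P$ adds the arc of the rim which crosses $S_2,\dots,S_5$. At interior
points of $P$ the link is a circle of length $2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
The two lemmas and (C1) show that $Y_t$ is nonpositively curved. The map $\phi$
sends the link of each $z_{j,k}$ onto a rim. At an interior point of an edge, the
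two halves of the link go to different tori, or to a torus and $P$. At every other
point the link goes onto one circle. So $\phi$ is injective on links, and (C3)
applies.
\end{proof}

\subsection{An F-Fiber Containing a Circle}\label{subsec:u}
By (C2), $\phi$ lifts to an isometric embedding of $\C$ in $X=\widetilde Y_t$. We
call its image $F$ and identify $F$ with $\C$. Let $p\in F$ be the point $0$. A
small ball about $p$ in $X$ is a Euclidean disk contained in $F$. So there is a
continuous map
\[
u:\overline X\setminus\{p\}\to S^1
\]
which sends $x$ to the initial direction of the geodesic from $p$ to $x$. On $F$
it is $z\mapsto z/|z|$, and it restricts to a homeomorphism $\partial F\to S^1$.
We will use the notation $F$, $p$, $u$ in the same way for the larger complexes
built below.

\begin{proof}[Proof of Theorem~\ref{Thm:fiber}]
In $\widetilde Y_0$ the path $\gamma\subset F$ is a geodesic ray; let $\zeta$ be
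its endpoint. Now let $t\ne0$, and let $\xi\in\partial F\subset\partial\widetilde Y_t$.
By \eqref{eq:arg}, some sequence of points of $\gamma$ converges to $\xi$ in the
metric of $\widetilde Y_t$. By cocompactness, this sequence stays within bounded
distance, in both metrics, of a sequence of orbit points $g_np$. Hence
$(\zeta,\xi)$ is in the F-set. The fiber over $\zeta$ therefore contains the circle
$\{\zeta\}\times\partial F$, and $u$ defines a retraction onto this circle.
\end{proof}

\section{Boundaries Which Are Not CE Equivalent}\label{sec:main}

\subsection{Overview of Proof}
Fix $d\ge3$. We glue a closed $d$-manifold to $Y_t$ along a graph containing
$\phi(\gamma)$. In the universal cover, the lifts of the manifold account for all
of the cohomology of the boundary in degree $d-1$. When $t=0$ these lifts are
convex, and their boundaries fit into compact parts of any infinite cyclic cover.
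When $t\ne0$, the lift containing $\gamma$ winds around $p$ infinitely often, and
this produces a spiral class.

\subsection{Attaching a Manifold}
Let $R\subset Y_t$ be the union of the curves $r$ of the tori $T^\pm_{0,k}$, for
$k=0,2,4,6$. Then $\phi(\gamma)\subset R$. The curve with index $k$ is cut into two
equal arcs by $r(9)=y_{0,k}$ and $r(0)=y_{0,k+2}$. So $R$ is a ring of four
circles, with four branch points $y_{0,k}$ and eight edges of equal length.

Let $L$ be a flag PL triangulation of $S^{d-1}$, with the metric in which every
edge of every spherical simplex has length $\pi/2$. Choose $L$ to have four
vertices which are pairwise at distance at least $2\pi$. A sufficiently fine
iterated barycentric subdivision will do. Indeed, it has four vertices as far apart
as we like in its $1$-skeleton, and the piecewise linear extension of edge-path
distance from a vertex is Lipschitz, with a constant depending only on $d$.

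Let $V$ be the vertex set of $L$ and put $I=[0,1]$. Let $M\subset I^V$ be the union
of all faces parallel to the faces $I^\sigma$, where $\sigma$ is a simplex of $L$.
Every vertex of $M$ has link $L$. So $M$ is a closed connected $d$-manifold, and it
is nonpositively curved by Gromov's flag condition \cite[\S1.2]{Davis}. It contains
the $1$-skeleton of the face $I^2\times I^2$ spanned at the origin by the four
chosen coordinates. With $O=\{(0,0),(1,1)\}\subset I^2$, the subgraph
\[
(\partial I^2\times O)\cup(O\times\partial I^2)
\]
is a ring of four circles. After rescaling $M$, it is isometric to $R$. Glue along
this isometry to form
\[
N_t=Y_t\cup_RM .
\]
The underlying space $N$ does not depend on $t$.

\begin{lemma}\label{lemma:N}
The complex $N_t$ is nonpositively curved, and $Y_t\to N_t$ is a local isometry.
When $t=0$, the inclusion $M\to N_0$ is also a local isometry.
\end{lemma}

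\begin{proof}
Only points $y\in R$ need attention. The link of $y$ is the union of the CAT(1)
spaces $\Lk(y,Y_t)$ and $\Lk(y,M)$ along the finite set of directions of $R$, so
it is locally CAT(1). Let $\delta_Y$ and $\delta_M$ be the least distance between
two of these directions, measured in the first space and in the second.

At a branch point of $R$ we have $\delta_M\ge2\pi$, by the choice of $L$. There the
four directions are $x_0^\pm,x_3^\pm$, so if $t=0$ then $\delta_Y\ge\pi$ by
Lemma~\ref{lemma:necklace}(3). At any other point $\delta_M\ge\pi$. There the two
directions are antipodal on the circle contributed by a torus, so $\delta_Y=\pi$.

Thus $\delta_Y+\delta_M\ge2\pi$ in all cases. An embedded circle which lies in
neither piece of the link contains an arc in each piece joining distinct
directions of $R$, so it has length at least $2\pi$. By (C1), the link is CAT(1).
Since $\delta_M\ge\pi$, adding $\Lk(y,M)$ creates no shortcut of length less than
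$\pi$ between points of $\Lk(y,Y_t)$. So $Y_t\to N_t$ is a local isometry. When
$t=0$ we have $\delta_Y\ge\pi$, and the same reasoning applies to $M$.
\end{proof}

Let $X_t$ be the universal cover of $N_t$. It contains the flat $F$, and $u$ is
defined as in Section~\ref{subsec:u}. Call the components of the preimage of $M$
\emph{sheets}. They form a locally finite family of disjoint closed sets,
independent of $t$. By (C2), each sheet is convex in $X_0$ and is a copy of the
universal cover of $M$. So each sheet $W$ is a contractible $d$-manifold, and by (H4),
\begin{equation}\label{eq:PD}
H^d_c(W)\cong\Z,\qquad H^n_c(W)=0\quad(n\ne d).
\end{equation}

\subsection{The Straight Case}

\begin{prop}\label{prop:straight}
The compactum $\partial X_0$ has no spiral class of degree $d-1$.
\end{prop}

\begin{proof}
Let $0\ne\alpha\in\cH^{d-1}(\partial X_0)$. By (H3), $\delta\alpha\in H^d_c(X_0)$
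is nonzero. The complement of the sheets is an open subset of a $2$-complex, so
its $H^d_c$ vanishes. Hence the restriction map
\[
H^d_c(X_0)\to\bigoplus_WH^d_c(W)
\]
is injective, and $\delta\alpha$ restricts nontrivially to some sheet $W$. Since $W$
is convex, naturality of $\delta$ for
$(\overline W,\partial W)\subset(\overline X_0,\partial X_0)$ shows that
$\alpha|_{\partial W}\ne0$.

Let $v:\partial X_0\to S^1$ be any map. As $d\ge3$, we have
$\cH^1(\partial W)\cong H^2_c(W)=0$. So $v|_{\partial W}=e^{i\psi}$ for some
continuous real function $\psi$. With $c=\max|\psi|$, the inclusion
$\partial W\to\partial X_0$ factors through $(\partial X_0)(v,c)$, by
$\xi\mapsto(\xi,\psi(\xi))$. Therefore $\alpha$ does not vanish on
$(\partial X_0)(v,c)$.
\end{proof}

\subsection{The Spiral Case}

\begin{prop}\label{prop:spiral}
If $t\ne0$, then $\partial X_t$ has a spiral class of degree $d-1$.
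\end{prop}

\begin{proof}
Write $X=X_t$. Let $W$ be the sheet containing $\gamma$, and let $W^\circ$ be $W$
minus the preimage of $R$. Then $W^\circ$ is open in $X$. It is the complement of a
graph in a manifold of dimension at least $3$, so it is connected and dense in $W$.
By (H3), the composition
\[
H^d_c(W^\circ)\to H^d_c(X)\to H^d_c(W)\cong\Z
\]
is an isomorphism. So there is a nonzero class $\alpha\in\cH^{d-1}(\partial X)$
such that $\delta\alpha$ comes from $H^d_c(W^\circ)$. We show that $\alpha$
vanishes on $K=(\partial X)(u,c)$, for every $c\ge0$.

Let $B$ be a small open disk about $p$, inside the lift of $P$. Put
\[
\overline E=\{(x,s)\in(\overline X\setminus B)\times[-c,c]:u(x)=e^{is}\},
\]
and let $q:\overline E\to\overline X$ be the projection. Then
$K=q^{-1}(\partial X)$. Put $E=\overline E\setminus K$. The deformation of
$\overline X\setminus B$ to the circle $\partial B$, along geodesics toward $p$,
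preserves $u$. It therefore lifts to a deformation retraction of $\overline E$ onto
$q^{-1}(\partial B)\cong[-c,c]$. So $\overline E$ is a contractible compactum, and
(H3) gives a commutative diagram
\[
\begin{array}{ccccc}
\cH^{d-1}(\partial X)&\xrightarrow{\ \cong\ }&H^d_c(X)&\longleftarrow&H^d_c(W^\circ)\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\cH^{d-1}(K)&\xrightarrow{\ \cong\ }&H^d_c(E)&\longleftarrow&H^d_c(q^{-1}W^\circ)
\end{array}
\]
whose vertical maps are induced by $q$. It suffices to show that the lower right
group is zero.

The sheet $W$ is simply connected and misses $B$, so $u|_W=e^{i\omega}$ for a
continuous $\omega:W\to\R$. By \eqref{eq:arg}, $\omega$ is unbounded on $\gamma$,
and hence on the dense set $W^\circ$. Now $q^{-1}W^\circ$ is homeomorphic to the
topological disjoint union of the sets
\[
\{x\in W^\circ:|\omega(x)+2\pi n|\le c\},\qquad n\in\Z .
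\]
Each of these is a closed subset of the connected orientable $d$-manifold
$W^\circ$, and none is all of $W^\circ$. By (H4), each has $H^d_c=0$. So
$H^d_c(q^{-1}W^\circ)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Combine Lemma~\ref{lemma:N} with Propositions~\ref{prop:invariant},
\ref{prop:straight} and~\ref{prop:spiral}.
\end{proof}

\begin{proof}[Proof of the Corollary]
For each $d=3,\dots,k+2$ take the $d$-dimensional complex $N_{t_d}$, with its own
parameter $t_d$. Form the wedge of these complexes at points of the tori outside
$P\cup R$. The wedge is nonpositively curved. In its universal cover, the complement
of all the sheets is still $2$-dimensional, and by \eqref{eq:PD} only the sheets of
dimension $d$ have nonzero $H^d_c$. The proofs of
Propositions~\ref{prop:straight} and~\ref{prop:spiral} now show that the boundary
has a spiral class of degree $d-1$ exactly when $t_d\ne0$. So the set
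$\{d:t_d\ne0\}$ is an invariant of CE equivalence.
\end{proof}

\section{Equivariant Equivalence in Dimension Two}\label{sec:equiv}

To prove Theorem~\ref{Thm:equiv} we mark the spiral by a sequence of involutions.
Their fixed sets can be followed through any equivariant equivalence, thanks to the
following theorem of Smith theory \cite[Chapter~III, \S7]{Bredon}.
\begin{itemize}
\item[(S)] If a finite $2$-group acts on a compactum with the mod $2$ \v Cech
cohomology of a point, then the fixed set also has the mod $2$ \v Cech cohomology of
a point. In particular, it is nonempty and connected.
\end{itemize}
By the universal coefficient theorem, this applies to fibers of acyclic maps.

\subsection{Doubling Along Mirrors}
For even $k$ put $\Delta_k=\Delta^+_{0,k}$ and $U_k=T^+_{0,k}$. For odd $k$ put
$\Delta_k=\Delta^-_{1,k}$ and $U_k=T^-_{1,k}$. The triangles $\Delta_k$ form a strip
along one side of $\gamma$, and $\phi(\Delta_k)\subset U_k$. Consider the
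subcomplexes
\[
D_0=U_0\cup U_1\cup U_4\cup U_5,\qquad D_1=U_2\cup U_3\cup U_6\cup U_7
\]
of $Y_t$. Let $Q=(\Z/2)^2$, with generators $\sigma_0$ and $\sigma_1$. Define
$\widehat Y_t$ to be the quotient of $Q\times Y_t$ by the relations
$(g,y)\sim(g\sigma_e,y)$ for $y\in D_e$, $e=0,1$. The group $Q$ acts on
$\widehat Y_t$, and the fixed set of $\sigma_e$ is the image of $Q\times D_e$.

\begin{lemma}
The complex $\widehat Y_t$ is nonpositively curved.
\end{lemma}

\begin{proof}
Let $y\in Y_t$, and put $\Lambda=\Lk(y,Y_t)$ and $L_e=\Lk(y,D_e)$. By the list
(A)--(D), the tori $U_k$ containing $y$ have at most three indices, which are
consecutive modulo $8$, and their circles form a string in the same order. So each
$L_e$ is empty or is a string of at most two circles, and $L_0\cup L_1$ is empty or
is a string of at most three.

Doubling a graph of girth at least $2\pi$ along a subgraph preserves this bound,
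provided that every excursion from the subgraph has length at least $\pi$. Indeed,
an embedded cycle lying in neither copy contains an excursion in each. By
Lemma~\ref{lemma:necklace}(2), this settles the case where at most one $L_e$ is
nonempty.

Otherwise, the link in $\widehat Y_t$ is obtained by doubling $\Lambda$ along $L_0$,
and then doubling the result along the union $L_1'$ of the two copies of $L_1$. The
first step preserves the girth bound. Consider an excursion from $L_1'$. If it
lies in one copy of $\Lambda$, it is an excursion from $L_1$ and has length at least
$\pi$. If not, it contains an excursion from $L_0\cup L_1$ in each copy, and its
length is at least $\pi/2+\pi/2$. So the second step also preserves the bound.
\end{proof}

Let $\widehat X_t$ be the universal cover of $\widehat Y_t$, and let $\widehat G$ be
the group of all lifts of elements of $Q$. It acts geometrically on $\widehat X_t$,
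and contains the torsion-free group $\pi_1\widehat Y_t$ with index $4$. By (C3), the
map $\phi$ into the copy $\{1\}\times Y_t$ lifts to a flat $F\subset\widehat X_t$.
Define $p$ and $u$ as before.

For $m\ge0$ let $F_m=\Delta_{2m}\cup\Delta_{2m+1}\subset F$. It projects into $D_e$,
where $e\equiv m\pmod2$. Let $\tau_m\in\widehat G$ be the lift of $\sigma_e$ which
fixes $F_m$ pointwise, and let $H_m\subset\widehat X_t$ be its fixed set. The group
$\widehat G$, the elements $\tau_m$ and the sets $H_m$ do not depend on $t$. Each
$H_m$ is closed and convex, and $\partial H_m$ is the fixed set of $\tau_m$ in
$\partial\widehat X_t$.

\begin{lemma}\label{lemma:chain}
\begin{enumerate}
\item The elements $\tau_m$ and $\tau_{m+1}$ are commuting involutions.
\item $d(p,H_m)\to\infty$ as $m\to\infty$.
\item There are continua $C_m\subset\partial H_m$ with
$C_m\cap C_{m+1}\ne\emptyset$ for all $m$.
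\end{enumerate}
\end{lemma}

\begin{proof}
The sets $F_m$ and $F_{m+1}$ share an edge, and every point stabilizer in
$\widehat G$ injects into $Q$. This proves (1).

Being connected, $H_m$ is a component of the preimage of the fixed set of
$\sigma_e$. These components form a locally finite family. The convex set
$H_m\cap F$ has nonempty interior in $F$, so it is the closure of its interior. It
is therefore contained in the union of the triangles which project into $D_e$. That
union is the disjoint union of the $F_{m'}$ with $m'\equiv m\pmod2$. Hence
$H_m\cap F=F_m$. So the $H_m$ are distinct, and (2) follows.

By (C2) and (C3), the torus $U_k$ lifts to a flat $E_k\subset\widehat X_t$
containing $\Delta_k$. We have $E_{2m}\cup E_{2m+1}\subset H_m$. The intersection
$E_k\cap E_{k+1}$ contains a line, namely the lift of the glued curve through the
common edge of $\Delta_k$ and $\Delta_{k+1}$. So consecutive circles $\partial E_k$
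meet, and $C_m=\partial E_{2m}\cup\partial E_{2m+1}$ satisfies (3).
\end{proof}

\subsection{Rates of Winding}

\begin{lemma}\label{lemma:drift}
Let $v:\partial\widehat X_t\to S^1$ be a map whose restriction to $\partial F$ is
homotopic to $u^n$. Then for all large $m$ there are continuous functions
$v_m:\partial H_m\to\R$ such that $v=e^{iv_m}$ on $\partial H_m$, such that
$v_m=v_{m+1}$ on $\partial H_m\cap\partial H_{m+1}$, and such that $|v_m-2ntm|$ is
bounded independently of $m$.
\end{lemma}

\begin{proof}
Write $X=\widehat X_t$, and let $B_\rho$ be the open ball of radius $\rho$ about
$p$. Since $S^1$ is an ANR, $v$ extends continuously to
$\overline X\setminus B_\rho$ for some $\rho>0$.

We claim that if $H$ is closed and convex and $d(p,H)\ge3\rho$, then
$v|_{\overline H}$ has a continuous real lift whose oscillation is bounded
independently of $H$. Let $\Pi$ be the geodesic retraction of the compactum
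$\overline X\setminus B_{3\rho}$ onto the sphere of radius $3\rho$. It is homotopic
to the identity of that compactum, so $v/(v\Pi)$ has a bounded real lift there. It
is thus enough to prove the claim for $v\Pi$.

The function $\beta=d(\cdot,H)$ is convex and $1$-Lipschitz. Let $x_0$ be the point
of $H$ nearest to $p$, and put $y_0=\Pi(x_0)$, so that $\beta(y_0)=\beta(p)-3\rho$.
For $x\in\overline H$ put $y=\Pi(x)$. Convexity of $\beta$ along the geodesic from
$p$ to $x$ gives $\beta(y)\le\beta(p)$. Let $y'$ be the point a fraction $\lambda$
of the way from $y$ to $y_0$. Then $\beta(y')\le\beta(p)-3\rho\lambda$ and
$d(y,y')\le6\rho\lambda$, so
\[
d(p,y')\ge\max\{3\rho\lambda,\ 3\rho-6\rho\lambda\}\ge\rho .
\]
The segments $[y,y_0]$ therefore contract $\Pi|_{\overline H}$ to a constant inside
the compact shell $\overline{B_{3\rho}}\setminus B_\rho$. They have length at most
$6\rho$, and $v$ is uniformly continuous on the shell. The claim follows.

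By Lemma~\ref{lemma:chain}(2), the claim gives lifts $v_m$ on $\overline{H_m}$ for
all large $m$. Normalize them inductively so that $v_m$ and $v_{m+1}$ agree at
$z_{0,2m+2}\in H_m\cap H_{m+1}$. They then agree on the connected set
$\overline{H_m}\cap\overline{H_{m+1}}=\overline{H_m\cap H_{m+1}}$.

On the compact annulus $\overline F\setminus B_\rho$ we have $v=u^ne^{i\eta}$ for
some continuous, hence bounded, real function $\eta$. The edge of $\gamma$ from
$z_{0,2m}$ to $z_{0,2m+2}$ lies in $H_m$. So \eqref{eq:arg} gives
\[
v_m(z_{0,2m+2})-v_m(z_{0,2m})=2nt+\eta(z_{0,2m+2})-\eta(z_{0,2m}).
\]
Summing, we see that $v_m(z_{0,2m})-2ntm$ is bounded. The bound on oscillation
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:equiv}]
Suppose that $\partial\widehat X_t$ and $\partial\widehat X_{t'}$ are equivariantly
CE equivalent. By Lemma~\ref{lemma:span} there are equivariant acyclic maps
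$f:Z\to\partial\widehat X_t$ and $f':Z\to\partial\widehat X_{t'}$. With
$C_m\subset\partial\widehat X_t$ as in Lemma~\ref{lemma:chain}, put
\[
J_m=\{z\in f^{-1}(C_m):\tau_mz=z\}.
\]
By (S), the map $J_m\to C_m$ of compacta has nonempty connected fibers. So $J_m$ is
connected. If $\xi\in C_m\cap C_{m+1}$, then the finite $2$-group
$\langle\tau_m,\tau_{m+1}\rangle$ acts on $f^{-1}(\xi)$, and by (S) it has a fixed
point there. So $J_m\cap J_{m+1}\ne\emptyset$. By equivariance, both $f$ and $f'$
take $J_m$ into the fixed set $\partial H_m$ of the corresponding boundary.

Let $w:\partial\widehat X_{t'}\to S^1$ be the restriction of the map $u$ for the
parameter $t'$. By (H1) and (H2), there are a map $v:\partial\widehat X_t\to S^1$
and a continuous $\psi:Z\to\R$ with $vf=(wf')e^{i\psi}$. Apply
Lemma~\ref{lemma:drift} to $v$ and to $w$. We obtain an integer $n$ and lifts
\[
v_m=2ntm+O(1),\qquad w_m=2t'm+O(1).
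\]
The continuous function $v_mf-w_mf'-\psi$ on $J_m$ takes values in $2\pi\Z$, so it
is constant. Since $J_m$ meets $J_{m+1}$, the constant does not depend on $m$. As
$\psi$ is bounded, $(nt-t')m$ is bounded, and so $t'=nt$. By symmetry, $t$ is also
an integer multiple of $t'$. Both are nonnegative, so $t=t'$.
\end{proof}

\end{document}
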